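\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\vrho}{{\boldsymbol{\rho}}}
\newcommand{\vk}{{\boldsymbol{k}}}
\newcommand{\X}{\widetilde{X}}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\Zl}{\overline{\Z}_\ell}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Span}{\operatorname{Span}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
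\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Constancy and Combinatorial Invariance]{Constancy and Combinatorial Invariance of Relative Malcev Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

\noindent The Malcev completion $\cS_\vrho$ of $\pi_1(X,x_0)$ relative to a homomorphism $\vrho$ into $(\C^*)^N$ was studied by Narkawicz \cite{Nar}, mainly for complements of hyperplane arrangements. He proved that for general $\vrho$ it is the fiber of a family, and that for a general character in a subtorus it depends only on the intersection poset. He left open whether it always depends only on the poset. We show that it does not, and we identify torsion in the values of $\vrho$ as the obstruction. We also show that the characteristic varieties of degree at least two, and the Betti numbers of the Milnor fiber, are not determined by the poset. Finally, for every smooth variety $X$, we prove that the isomorphism class of $\cS_\vrho$ is constant on each piece of an explicit countable partition of the space of all $\vrho$.

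\subsection{The Relative Completion}

\noindent Set $\pi=\pi_1(X,x_0)$ and $\T=\Hom(\pi,\C^*)$. For $\vrho\in\T^N$, write $D_\vrho$ for the Zariski closure of $\vrho(\pi)$ in $\G_m^N$. The relative completion is the universal extension
$$
1\longrightarrow \U_\vrho\longrightarrow \cS_\vrho\longrightarrow D_\vrho\longrightarrow 1
$$
with prounipotent kernel to which $\vrho$ lifts. The lift is denoted $\theta_\vrho$, and the Lie algebra of $\U_\vrho$ is denoted $\fu_\vrho$. Two relative completions are \emph{isomorphic as extensions} if some isomorphism of proalgebraic groups between them commutes with their maps to $\G_m^N$.

\subsection{Dependence on the Intersection Poset}

\noindent If two labelled arrangements have the same intersection poset, their character tori are identified by matching meridians. An invariant of the pair $(X,\vrho)$ is \emph{combinatorially determined} if it is unchanged by such identifications. Narkawicz \cite[Theorem 1.4]{Nar} proved this for $\cS_\rho$ when $N=1$ and $\rho$ lies in a subtorus of $\T$ and outside countably many proper subvarieties of it. The question for arbitrary $\vrho\in\T^N$ is answered by our first theorem.

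\begin{theorem}\label{Dichotomy}
Let $G$ be a subgroup of $\C^*$. The group $\cS_\vrho$ is combinatorially determined for all arrangements, all $N$, and all $\vrho\colon\pi\to G^N$ if and only if $G$ is torsion-free. More precisely:
\begin{enumerate}
\item[(a)] If $G$ is torsion-free, then $\cS_\vrho$ is combinatorially determined as an extension.
\item[(b)] For each prime $p$, there are two arrangements of $4p+13$ lines in $\PP^2$ with the same intersection poset, and a homomorphism $\vrho$ onto $\mu_p^2$, for which the two Lie algebras $\fu_\vrho/[\fu_\vrho,[\fu_\vrho,\fu_\vrho]]$ are not isomorphic. In particular, the two groups $\cS_\vrho$ are not isomorphic.
\end{enumerate}
\end{theorem}

Part (a) is a modest refinement of the argument in \cite{Nar}, and the main point is (b). For $p=2$ the arrangements have $21$ lines and are defined over $\Q$. The extension can also fail to be combinatorial when $N=1$.

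\begin{theorem}\label{OneCharacter}
There are two line arrangements with the same intersection poset, and a character $\rho$ of order $5$, for which the two groups $\cS_\rho$ are not isomorphic as extensions.
\end{theorem}

The group $\pi$ is not combinatorially determined, by Rybnikov \cite{Ryb}. Neither is the torsion in its lower central series quotients \cite{AGV}, nor its profinite completion \cite{Suc26}. Those examples are detected in nilpotent quotients of $\pi$, by information that is lost over $\C$. The invariants used here are linear algebra over $\C$.

\subsection{Characteristic Varieties and Milnor Fibers}

\noindent Write $\cL_\rho$ for the local system of $\rho\in\T$, and set
$$
\V^i_m(X)=\{\rho\in\T:\dim H^i(X,\cL_\rho)\ge m\}.
$$
Twisted cohomology in degree one gives the generators of $\fu_\vrho$, and in degree two it bounds the relations. Whether the varieties $\V^i_m(X)$ and the Betti numbers of the Milnor fiber are combinatorially determined are long-standing questions; see \cite{Suc14,GV,Suc26}. Counterexamples are known when the poset is replaced by weaker numerical data (a result of Artal, see \cite{GV}), and when lines are replaced by topologically embedded spheres \cite{Sug}. We give counterexamples among linear arrangements.

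\begin{theorem}\label{Planes}
There are two arrangements of $13$ planes in $\PP^3$, defined over $\Q$ and with the same intersection poset, and a character $\rho$ of order $2$, such that the complements satisfy
$$
\dim H^2(X_+,\cL_\rho)=1\qquad\text{and}\qquad H^2(X_-,\cL_\rho)=0.
$$
For every $i\ge2$, the variety $\V^i_1$ is not combinatorially determined.
\end{theorem}

\begin{corollary}\label{Milnor}
There are two central arrangements of $74$ hyperplanes in $\C^{13}$ with the same intersection poset whose Milnor fibers have different Betti numbers $b_{11}$.
\end{corollary}

\subsection{Constancy Along Torsion Cosets}

\noindent For an irreducible subvariety $Y$ of $\T^N$, Narkawicz constructed a group scheme $\cS_Y$ over $Y$. His constancy theorem \cite[Theorem 1.6]{Nar} says that, under a hypothesis on the groups $D_\vrho$, its fiber at a general $\vrho\in Y$ is $\cS_\vrho$. It does not locate the exceptional points, and it does not compare two different fibers. For algebraic varieties we do both.

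A \emph{torsion coset} in $\T^N$ is a translate of a subtorus by a point of finite order. If $Z$ is one, let $Z^\circ$ be the set of points of $Z$ that lie in no smaller torsion coset. The sets $Z^\circ$ partition $\T^N$. A \emph{monomial} is a function $\lambda(\vrho)=\rho_1(\gamma_1)\cdots\rho_N(\gamma_N)$ with $\gamma_i\in\pi$. Let $R_Z$ be the ring obtained from $\cO(Z)$ by inverting all nonzero elements $\lambda-1$, where $\lambda$ is a monomial.

\begin{theorem}\label{Constancy}
Let $X$ be a smooth connected complex algebraic variety, and let $Z\subset\T^N$ be a torsion coset.
\begin{enumerate}
\item[(a)] The groups $\cS_\vrho$, for $\vrho\in Z^\circ$, are all isomorphic as extensions.
\item[(b)] There is a flat affine group scheme $\mathcal G$ over $R_Z$, with a homomorphism $\pi\to\mathcal G(R_Z)$, that specializes to $(\cS_\vrho,\theta_\vrho)$ at every $\vrho\in Z^\circ$.
\end{enumerate}
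\end{theorem}

Thus only countably many isomorphism classes occur as $\vrho$ ranges over $\T^N$. If $Y$ is any irreducible subvariety and $Z$ is the smallest torsion coset containing it, then the general point of $Y$ lies in $Z^\circ$. The general fibers of $\cS_Y$ are therefore isomorphic to one another. The proof rests on a theorem of Esnault and Kerz \cite{EK}. The corresponding statement for the numbers $\dim H^i(X,\cL_\rho)$ is the known structure theorem for jumping loci; see \cite{BW,EK}.

\subsection{What Remains Open}

\noindent We do not decide whether $\V^1_m$, or the first Betti number of the Milnor fiber, is combinatorially determined. For $N=1$ we also do not decide whether $\cS_\rho$ is combinatorially determined once its map to $\G_m$ is forgotten.

\section{Notation and Conventions}\label{Conventions}

\noindent This section fixes notation and states the facts about arrangements that we quote.

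For $\vk\in\Z^N$ we write $\vrho^\vk=\rho_1^{k_1}\cdots\rho_N^{k_N}$. The group of $r$-th roots of unity is $\mu_r$. Arrangements are projective, and an affine arrangement is completed by the hyperplane at infinity. If the hyperplanes have equations $f_j$, then $H^1(X,\C)$ consists of the forms $\omega_a=\sum a_j\,d\log f_j$ with $\sum a_j=0$. These generate the Orlik--Solomon algebra $A^\bullet\cong H^\bullet(X,\C)$, which depends only on the poset \cite{OT}.

\begin{theorem}[Esnault, Schechtman, and Viehweg \cite{ESV}]\label{ESV}
Suppose that for each nonempty intersection $S$ of hyperplanes, the sum of the $a_j$ over the hyperplanes containing $S$ is not a nonzero integer. Then the inclusion of $(A^\bullet,-\omega_a)$ in the de Rham complex $(E^\bullet(X),d-\omega_a)$ is a quasi-isomorphism. \qed
\end{theorem}

For a space $X$, let $K(X)$ be the kernel of the cup product $\bigwedge^2H^1(X,\C)\to H^2(X,\C)$. A subspace $V$ of $H^1(X,\C)$ is \emph{isotropic} if $\bigwedge^2V\subset K(X)$. For a multiple point $P$ of a line arrangement, let $V_P$ be the space of forms $\omega_a$ with poles only on lines through $P$. Its dimension is one less than the multiplicity of $P$. By the Orlik--Solomon relations, $K(X)=\sum_P\bigwedge^2V_P$.

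\begin{theorem}[Pereira and Yuzvinsky {\cite[Section 5.2]{PY}}]\label{PY}
For a line arrangement, the maximal isotropic subspaces of dimension at least $5$ are the spaces $V_P$ with $P$ of multiplicity at least $6$. \qed
\end{theorem}

\begin{theorem}[Papadima and Suciu {\cite[Theorem C]{PS}}]\label{PS}
Let $X$ be an arrangement complement, let $\nu\in H^1(X,\Z)$, and let $\rho=\xi^\nu$, where $\xi\in\C^*$ has prime order $p$. Then $\dim H^1(X,\cL_\rho)$ is at most the dimension of the first cohomology of the complex $(H^\bullet(X,\F_p),\nu\cup\cdot)$. \qed
\end{theorem}

\section{Relative Completion and the Intersection Poset}

\noindent In this section, we prove Theorems \ref{Dichotomy} and \ref{OneCharacter}. When there is no torsion, one logarithm serves for all the characters $\vrho^\vk$ at once. When $\vrho$ has finite image, $\cS_\vrho$ records the cup product of a finite cover.

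\subsection{Torsion-Free Values}

\begin{proof}[Proof of Theorem \ref{Dichotomy}(a)]
We may assume that $G$ is finitely generated, and hence free abelian. Choose a homomorphism $l\colon G\to\C$ with $e^{2\pi i\,l(g)}=g$. If $l(g)$ is an integer, then $g=1$ and so $l(g)=0$.

Let $\gamma_j$ be the meridians. For a character $\alpha$ of $D_\vrho$, with representation $V_\alpha$, set $a(\alpha)_j=l(\alpha(\vrho(\gamma_j)))$. These numbers have sum zero and are additive in $\alpha$, and the connection $d-\omega_{a(\alpha)}$ has monodromy $\alpha\circ\vrho$. We obtain a $D_\vrho$-equivariant inclusion of commutative differential graded algebras
$$
\bigoplus_{\alpha}(A^\bullet,-\omega_{a(\alpha)})\otimes V_\alpha^*\ \hookrightarrow\ \bigoplus_{\alpha}(E^\bullet(X),d-\omega_{a(\alpha)})\otimes V_\alpha^*=E^\bullet(X,\cO_\vrho).
$$
Every partial sum of the $a(\alpha)_j$ lies in $l(G)$, so this is a quasi-isomorphism by Theorem \ref{ESV}. Evaluation at $x_0$ restricts on the left side to the projection onto its degree-zero part $\cO(D_\vrho)$.

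By Hain's de Rham theorem \cite{Hain}, the Hopf algebra $\cO(\cS_\vrho)$, with its subalgebra $\cO(D_\vrho)$, is $H^0$ of the reduced bar construction $B(\C,E^\bullet(X,\cO_\vrho),\cO(D_\vrho))$. The bar construction preserves quasi-isomorphisms, so we may use the algebra on the left instead. That algebra depends only on the poset and the elements $\vrho(\gamma_j)$.
\end{proof}

\subsection{Finite Covers}

\noindent The following lemma is standard.

\begin{lemma}\label{Cover}
Suppose that $\vrho$ has finite image, and let $\X\to X$ be the corresponding cover. The Lie algebra $\fu_\vrho/[\fu_\vrho,[\fu_\vrho,\fu_\vrho]]$ determines the pair $(H^1(\X,\C),K(\X))$. The extension $\cS_\vrho$ determines this pair together with the action of the deck group $D_\vrho$.
\end{lemma}

\begin{proof}
The subgroup $\pi'=\ker\vrho$ is Zariski dense in $\U_\vrho$. Representations of $\cS_\vrho$ are the representations of $\pi$ that are unipotent on $\pi'$. Each unipotent representation of $\pi'$ is a summand of the restriction of one of these, namely of the induced representation. Thus $\U_\vrho$ is the Malcev completion of $\pi'=\pi_1(\X)$, compatibly with conjugation by $\pi$. It follows that $H^1(\X,\C)$ is dual to $\operatorname{gr}_1\fu_\vrho$, and that $K(\X)$ is the image of the dual of the bracket $\bigwedge^2\operatorname{gr}_1\fu_\vrho\to\operatorname{gr}_2\fu_\vrho$ \cite{Sul}.
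\end{proof}

\subsection{Triangular Arrangements}

\noindent On $\PP^2$, set $x_1=z_2/z_3$, $x_2=z_3/z_1$, and $x_3=z_1/z_2$. Let $E=(E_1,E_2,E_3)$ be a triple of finite subsets of $\C^*$. Define $\A(E)$ to consist of the coordinate lines and the lines $x_k=e$ for $e\in E_k$. Let $\cH(E)$ be the hypergraph on $E_1\sqcup E_2\sqcup E_3$ whose edges are the triples $(e,f,g)\in E_1\times E_2\times E_3$ with $efg=1$. Apart from the three coordinate vertices, $\A(E)$ has one triple point for each edge and otherwise only double points. Its poset is therefore determined by $\cH(E)$ with its three parts.

Fix a prime $p$, and let $\vrho\colon\pi\to\mu_p^2$ be the monodromy of $(x_1^{1/p},x_2^{1/p})$. Its values on the meridians do not depend on $E$. The cover $\X$ is the complement of $\A(\widetilde E)$, where $\widetilde E_k$ is the set of all $p$-th roots of elements of $E_k$. We will vary $E$ so that $\cH(E)$ is unchanged while $\cH(\widetilde E)$ changes.

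The construction joins two copies of a configuration and twists one of them, as in \cite{Ryb,GV}. Kummer covers branched over a triangle were applied to Zariski tuples of curves in \cite{ACM}.

Set $m=3p$, $I=\{0,\dots,p\}$, and $J=\{1,\dots,p\}$, and define sets of integers
\begin{align*}
M_1&=I\cup(m+I),\\
M_2&=\{0,\ p,\ 2m,\ 2m+1,\ 4m,\ 4m+1\},\\
M_3&=\{p,\ m+p\}\cup(2m+J)\cup(5m+J).
\end{align*}
Since $m>2p$, the pairs $(a,b)\in M_1\times M_2$ with $a+b\in M_3$ are exactly
\begin{equation}\label{Edges}
\begin{gathered}
(0,p),\quad (p,0),\quad (m,p),\quad (m+p,0),\\
(j,2m),\quad (j-1,2m+1),\quad (m+j,4m),\quad (m+j-1,4m+1)\qquad(j\in J).
\end{gathered}
\end{equation}
For $\epsilon\in\mu_p$, define $s_k\colon M_k\to\mu_p$ by $s_1(a)=\epsilon^a$ for $a\in I$, by $s_2(2m+1)=\epsilon$, and by $s_3(2m+j)=\epsilon^j$ for $j\in J$. All other values are $1$. Then $s_1(a)s_2(b)=s_3(a+b)$ for every pair in \eqref{Edges}. Set
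$$
E_1^\epsilon=\{s_1(a)2^a\}_{a\in M_1},\qquad E_2^\epsilon=\{s_2(b)2^b\}_{b\in M_2},\qquad E_3^\epsilon=\{s_3(c)^{-1}2^{-c}\}_{c\in M_3}.
$$
Comparing absolute values shows that the edges of $\cH(E^\epsilon)$ are given by \eqref{Edges} for every $\epsilon$. Call this hypergraph $\cH$. It is connected. The arrangements $\A(E^\epsilon)$ have $4p+13$ lines and a common poset.

For a finite hypergraph $\mathcal N$, let $\delta(\mathcal N)$ be the dimension of the space of $\F_p$-valued functions on the vertices whose sum on each edge is zero.

\begin{lemma}\label{Delta}
We have $\delta(\cH(\widetilde E^\epsilon))=\delta(\cH)+1$ if $\epsilon=1$, and $\delta(\cH(\widetilde E^\epsilon))=\delta(\cH)$ otherwise.
\end{lemma}

\begin{proof}
Let $\zeta$ generate $\mu_p$, and let $\phi$ be such a function on $\cH(\widetilde E^\epsilon)$. If $\zeta efg=1$, then the edges $(\zeta e,f,g)$, $(e,\zeta f,g)$, and $(e,f,\zeta g)$ give
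$$
\phi(\zeta e)-\phi(e)=\phi(\zeta f)-\phi(f)=\phi(\zeta g)-\phi(g).
$$
Any two of $e,f,g$ can be chosen freely in their $\mu_p$-orbits. As $\cH$ is connected, $\phi(\zeta x)-\phi(x)$ is therefore a constant $c(\phi)$. The functions with $c(\phi)=0$ are those pulled back from $\cH$.

If $c(\phi)\ne0$, then $\phi$ has exactly one zero in each orbit. These zeros form a \emph{section}: a choice of $p$-th roots whose product over each edge of $\cH$ is $1$. Conversely, a section $\{\tilde e\}$ gives the function $\phi(\zeta^i\tilde e)=i$, with $c(\phi)=1$. It remains to see when a section exists.

If $\epsilon=1$, take the positive real roots. Suppose that a section is given, with roots $\alpha_a$ for $a\in M_1$ and $\beta_b$ for $b\in M_2$. The second line of \eqref{Edges} gives $\alpha_j/\alpha_{j-1}=\beta_{2m+1}/\beta_{2m}$ and $\alpha_{m+j}/\alpha_{m+j-1}=\beta_{4m+1}/\beta_{4m}$ for $j\in J$. Multiplying over $J$, we get $\alpha_p/\alpha_0=2\epsilon$ and $\alpha_{m+p}/\alpha_m=2$. By the first line of \eqref{Edges}, both ratios equal $\beta_p/\beta_0$. Thus $\epsilon=1$.
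\end{proof}

\begin{proof}[Proof of Theorem \ref{Dichotomy}(b)]
Write $E=E^\epsilon$. By Lemmas \ref{Cover} and \ref{Delta}, it suffices to recover the number $\delta(\cH(\widetilde E))+\delta(\cH)$ from the pair $(H^1(\X,\C),K(\X))$.

By Theorem \ref{PY}, this pair determines the spaces $V_1,V_2,V_3$ of the coordinate vertices of $\A(\widetilde E)$, up to order. It therefore determines the sum $\mathfrak t$ of the three lines $V_k\cap(V_i+V_j)$, where $\{i,j,k\}=\{1,2,3\}$. This is the space of forms with poles only on the coordinate lines. Taking residues gives
$$
H^1(\X,\C)/\mathfrak t=\overline V_1\oplus\overline V_2\oplus\overline V_3,
$$
where the image $\overline V_k$ of $V_k$ has basis $\widetilde E_k$. The image $\overline K$ of $K(\X)$ is spanned by the spaces $\bigwedge^2\overline V_k$ and by the elements $e\wedge f+f\wedge g+g\wedge e$, one for each edge of $\cH(\widetilde E)$.

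Consider the triples of nonzero vectors $u\in\overline V_1$, $v\in\overline V_2$, $w\in\overline V_3$ such that
\begin{equation}\label{Triple}
u\wedge v+v\wedge w+w\wedge u\in\overline K.
\end{equation}
Let $\mathcal N$ be the hypergraph whose edges are the resulting sets $\{\C u,\C v,\C w\}$ and whose vertices are the lines that occur in them. It does not depend on the order of the $V_k$, so it is an invariant of the pair.

Suppose that \eqref{Triple} holds, and let $S_k\subset\widetilde E_k$ be the supports of $u,v,w$. Two vertices of $\cH(\widetilde E)$ lie in at most one edge. Comparing coefficients, any $e\in S_1$ and $f\in S_2$ lie in an edge $(e,f,g)$, and $u_ev_f=v_fw_g=w_gu_e$. Hence $g\in S_3$ and $u_e=v_f=w_g$. The same holds with the indices permuted. So $u,v,w$ are a common multiple of the indicator vectors of their supports, and $S_iS_j\subset S_k^{-1}$ in $\C^*$.

These inclusions force the $S_k$ to have the same size, and $S_1f=S_3^{-1}$ for all $f\in S_2$. Thus $S_2$ lies in a coset of the stabilizer $\mu$ of $S_1$. Since $|\mu|\le|S_1|$, each $S_k$ is a coset of $\mu$. The elements of $E_k$ have distinct absolute values, so $\mu$ is trivial or $\mu_p$. Conversely, cosets $S_k\subset\widetilde E_k$ of either group $\mu$ with $S_1S_2S_3=\mu$ give a solution of \eqref{Triple}. Therefore $\mathcal N\cong\cH(\widetilde E)\sqcup\cH$, and $\delta(\mathcal N)$ is the required number.
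\end{proof}

A subgroup of $\C^*$ with torsion contains some $\mu_p$, so this completes the proof of Theorem \ref{Dichotomy}.

\subsection{A Single Character}

\noindent Let $\zeta$ be a primitive fifth root of unity. Begin with the $16$ lines
$$
(y^5-1)(z^5-1)(y^5-z^5)(z-2)=0
$$
in $\C^2$ and the line at infinity. For $k=0,1,2,3$, add $6+k$ lines through $P_k=(\zeta^k,2)$. Choose their slopes to be rational, and so that away from $P_k$ they meet the other lines only in double points. Call the result $\A(\zeta)$. Its Galois conjugate $\A(\zeta^2)$ has the same poset. The added lines serve to mark four of the vertical lines, by a triangle argument of the kind used in \cite{ACCM}.

Let $\rho$ be the monodromy of
$$
u=\bigl((y^5-1)/(z^5-1)\bigr)^{1/5}.
$$
It takes the same values on corresponding meridians of the two arrangements. Let $\X$ be the associated cover, and let $W\subset H^1(\X,\C)$ be the eigenspace on which the deck group acts as it does on $u$. Set $v=uz/y$. Then
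$$
u^5-1=\frac{y^5-z^5}{z^5-1}\qquad\text{and}\qquad v^5-1=\frac{u^5-1}{y^5},
$$
so $u$ and $v$ are morphisms $\X\to\PP^1-\mu_5$. The forms $\psi_1=du/(u^5-1)$ and $\psi_2=dv/(v^5-1)$ are therefore logarithmic. Recall that logarithmic forms inject into cohomology \cite[(3.2.13), (3.2.14)]{Del}. With $\alpha=dy/(y^5-1)$, $\beta=dz/(z^5-1)$, and $w=u/(u^5-1)$, we have
\begin{equation}\label{Psi}
\psi_1=w\,(y^4\alpha-z^4\beta),\qquad \psi_2=w\,(y^3z\,\alpha-y^4\beta).
\end{equation}

\begin{lemma}
The forms $\psi_1$ and $\psi_2$ are a basis of $W$.
\end{lemma}

\begin{proof}
They are independent by \eqref{Psi}. We apply Theorem \ref{PS} with $p=5$, where $\nu$ is $1$ on the lines $y^5=1$, is $-1$ on the lines $z^5=1$, and is $0$ elsewhere. Suppose that $\nu\cup\eta=0$ modulo $5$. The line $z=2$ and each added line meet the support of $\nu$ in some double point, so $\eta$ has coefficient zero on them. Let $a_i,b_j,c_k$ be its coefficients on $y=\zeta^i$, $z=\zeta^j$, and $y=\zeta^kz$. The triple point $(\zeta^i,\zeta^j)$ gives $a_i+b_j+c_{i-j}=0$. Then $a_{i+1}-a_i=c_k-c_{k+1}$ for all $i$ and $k$, so $\eta$ is determined by $a_0$, $a_1$, and $b_0$. Dividing by $\nu$ gives $\dim W\le2$.
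\end{proof}

\begin{proof}[Proof of Theorem \ref{OneCharacter}]
We recover $\zeta+\zeta^{-1}$ from the extension $\cS_\rho$. By Lemma \ref{Cover}, the extension determines $H^1(X,\C)$, $K(X)$, $W$, and the kernel of the cup product on $H^1(X,\C)\otimes W$.

The points of multiplicity at least $6$ are the common point of the vertical lines, the common point of the horizontal lines, and $P_0,\dots,P_3$. Their multiplicities are $6,7,\dots,11$. By Theorem \ref{PY}, each of the corresponding spaces $V_y,V_z,V_{P_0},\dots,V_{P_3}$ is determined. So are the four lines
$$
V_y\cap(V_z+V_{P_k})=\C\,\omega_k,\qquad \omega_k=\frac{dy}{y-\zeta^k}=\sum_{i=0}^4\zeta^{k(4-i)}y^i\alpha.
$$
So is the smallest subspace $Q\subset V_y$ such that the kernel of the cup product on $(V_y\oplus V_z)\otimes W$ lies in $(Q\oplus V_z)\otimes W$.

The elements of $V_y$ are the forms $f(y)\alpha$ with $f$ a polynomial of degree at most $4$. The elements of $V_z$ have the form $g(z)\beta$ with $g$ rational, and all polynomials of degree at most $4$ occur. By \eqref{Psi}, the equation $\sum_i(f_i\alpha+g_i\beta)\wedge\psi_i=0$ reads
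$$
f_1(y)z^4+y^4g_1(z)+y^4f_2(y)+y^3z\,g_2(z)=0.
$$
Comparing powers of $y$ shows that $f_1\in\Span(y^3,y^4)$ and that $f_2$ is constant. There are solutions with $(f_1,g_2)=(y^3,-z^3)$, with $(f_1,g_1)=(y^4,-z^4)$, and with $(f_2,g_1)=(1,-1)$, the other entries being zero. Thus $Q=\Span(\alpha,y^3\alpha,y^4\alpha)$.

Modulo $Q$, the form $\omega_k$ is proportional to $\zeta^k y\alpha+y^2\alpha$. The four lines $\C\omega_k$ therefore give the points $1,\zeta,\zeta^2,\zeta^3$ of the projective line $\PP(V_y/Q)$. Their cross-ratio is
$$
\frac{(1-\zeta^2)(\zeta-\zeta^3)}{(1-\zeta^3)(\zeta-\zeta^2)}=\frac{2+\zeta+\zeta^{-1}}{1+\zeta+\zeta^{-1}},
$$
and it changes when $\zeta$ is replaced by $\zeta^2$.
\end{proof}

\section{Characteristic Varieties of Higher Degree}

\noindent In this section, we prove Theorem \ref{Planes} and Corollary \ref{Milnor}. We build a closed chain of planes that carries a twisted cohomology class exactly when a certain sign is $+1$. The sign is a holonomy, analogous to the invariant of line arrangements of Artal, Florens, and Guerville-Ball\'e \cite{AFG}. What dimension three adds is that the lines on which the local system is trivial move in families.

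\subsection{A Local System on a Torus}

\noindent Let $T\subset\PP^3$ be the complement of the coordinate planes, and set $\widetilde T=(\C^*)^3$. The homomorphism
$$
\varpi\colon\widetilde T\longrightarrow T,\qquad (t_1,t_2,t_3)\longmapsto[t_1t_2t_3:t_1:t_2:t_3],
$$
is a double cover with kernel $\pm1=\pm(1,1,1)$. Let $\cL$ be the anti-invariant part of $\varpi_*\C$. Since $x_0x_1x_2x_3$ pulls back to a square, $\cL$ has monodromy $-1$ around each coordinate plane. It is self-dual, and $H_c^\bullet(T,\cL)=0$. The group $\widetilde T$ acts by translation on the pair $(T,\cL)$. The element $-1$ acts trivially on $T$ and by $-1$ on $\cL$.

Planes and lines will be identified with their intersections with $T$. Let $H$ be the plane $x_0+x_1+x_2+x_3=0$. For $k=1,2,3$, let $\Lambda_k\subset H$ be the line $x_0+x_k=0$, and let $\widetilde T_k\cong\C^*$ be the $k$-th coordinate subgroup of $\widetilde T$. Then $\widetilde T_k$ acts simply transitively on $\Lambda_k$. For example, $\Lambda_1=\{[t:-t:1:-1]\}$.

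\begin{lemma}\label{OnePlane}
The lines in $H$ on which $\cL$ is trivial are $\Lambda_1,\Lambda_2,\Lambda_3$. We have $H^3_c(H,\cL)=0$, and each restriction $H^2_c(H,\cL)\to H^2_c(\Lambda_k,\cL)$ is an isomorphism of one-dimensional spaces.
\end{lemma}

\begin{proof}
The surface $H$ is the complement of four lines in general position in $\PP^2$. The local system is trivial on a fifth line exactly when that line meets the four only at their double points. This gives the first statement.

The fundamental group of $H$ is abelian and $\cL$ is nontrivial, so $H^0(H,\cL)$ and $H^1(H,\cL)$ vanish. As $H$ is affine with Euler characteristic $1$, duality shows that $H_c^\bullet(H,\cL)$ is one-dimensional and lies in degree $2$. Placing $\Lambda_k$ at infinity identifies $H-\Lambda_k$ with $(\C-\{0,1\})^2$, with $\cL$ nontrivial on each factor. Thus $H^3_c(H-\Lambda_k,\cL)=0$, and the restriction to $H^2_c(\Lambda_k,\cL)\cong\C$ is surjective.
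\end{proof}

\subsection{Closed Chains of Planes}

\noindent Read the index of $\widetilde T_k$ and of $\Lambda_k$ modulo $3$. For $\epsilon=\pm1$, let $\mathcal P_\epsilon$ be the set of sequences $(g_j)_{j\in\Z}$ in $\widetilde T$ such that
$$
g_j/g_{j-1}\in\widetilde T_j\qquad\text{and}\qquad g_{j+9}=\epsilon g_j.
$$
Any seven consecutive terms may be prescribed freely, subject to the first condition, and they determine the sequence. Indeed, the three remaining steps lie in the three different coordinate subgroups, so there is exactly one way to close the chain. In particular, $\mathcal P_\epsilon\cong(\C^*)^9$ over $\Q$.

A point of $\mathcal P_\epsilon$ gives planes $H_j=g_jH$, indexed by $j\in\Z/9\Z$. The planes $H_{j-1}$ and $H_j$ both contain the line $\ell_j=g_{j-1}\Lambda_j=g_j\Lambda_j$. Let $\A_\epsilon$ consist of the nine planes $H_j$ and the four coordinate planes, and let $X_\epsilon$ be its complement.

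\begin{lemma}\label{Generic}
For points in suitable nonempty Zariski open subsets of $\mathcal P_+$ and $\mathcal P_-$, the following hold.
\begin{enumerate}
\item[(i)] The nine planes $H_j$ are distinct. The lines that lie in at least two of them and on which $\cL$ is trivial are the nine lines $\ell_j$, and each lies in exactly two.
\item[(ii)] The arrangements $\A_+$ and $\A_-$ have the same intersection poset.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g_j\ne g_{j-1}$, then $H_{j-1}\cap H_j=\ell_j$. Two indices that are not adjacent modulo $9$ can be represented by $i,j$ with $2\le j-i\le4$. Suppose that $H_i\cap H_j$ contains a line on which $\cL$ is trivial. By Lemma \ref{OnePlane}, this line is $g_i\Lambda_k=g_j\Lambda_{k'}$ for some $k$ and $k'$. Comparing stabilizers gives $k=k'$ and $g_j/g_i\in\pm\widetilde T_k$. This is a proper closed condition, because the steps from $g_i$ to $g_j$ are free and involve at least two coordinates. This proves (i).

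The poset is determined by which $4\times4$ determinants of the equations vanish. Since $\mathcal P_\epsilon$ is irreducible, it suffices to show that each determinant vanishes identically on $\mathcal P_+$ if and only if it does so on $\mathcal P_-$. A determinant omits at least five of the nine planes $H_j$, and so it omits two adjacent ones. It is therefore a function of seven consecutive terms $g_j$. These range over the same set for both signs, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Planes}]
Choose rational points in the open sets of Lemma \ref{Generic}. Let $\rho$ be $-1$ on the meridians of the coordinate planes and $1$ on those of the $H_j$, so that $\cL_\rho$ is the restriction of $\cL$. Set $\Sigma=\bigcup_jH_j\subset T$. Since $H^\bullet_c(T,\cL)=0$, Poincar\'e duality gives
$$
H^2(X_\epsilon,\cL)^*\cong H^4_c(X_\epsilon,\cL)\cong H^3_c(\Sigma,\cL).
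$$
Define $\mathcal Q$ by the exact sequence of sheaves on $\Sigma$
$$
0\longrightarrow\cL|_\Sigma\longrightarrow\bigoplus_j\cL|_{H_j}\longrightarrow\mathcal Q\longrightarrow0.
$$
It is supported on the pairwise intersections. Away from finitely many points, its restriction to a line lying in $r$ of the planes is a sum of $r-1$ copies of $\cL$. Such a line contributes to $H^2_c(\mathcal Q)$ only if $\cL$ is trivial on it. By Lemmas \ref{OnePlane} and \ref{Generic}(i), $H^3_c(\Sigma,\cL)$ is therefore the cokernel of the map
$$
\partial\colon\bigoplus_{j\in\Z/9\Z}H^2_c(H_j,\cL)\longrightarrow\bigoplus_{j\in\Z/9\Z}H^2_c(\ell_j,\cL),\qquad (\partial\xi)_j=\xi_j|_{\ell_j}-\xi_{j-1}|_{\ell_j}.
$$
Both spaces have dimension $9$, so we may compute the kernel instead.

Choose a generator $\eta$ of $H^2_c(H,\cL)$. For $j\in\Z$, let $\eta_j\in H^2_c(H_j,\cL)$ be its translate by $g_j$. Then $\eta_{j+9}=\epsilon\eta_j$. The group $\widetilde T_j$ is connected and acts on the pair $(\ell_j,\cL)$, so it acts trivially on $H^2_c(\ell_j,\cL)$. Hence $\eta_j|_{\ell_j}=\eta_{j-1}|_{\ell_j}$, and this class is nonzero by Lemma \ref{OnePlane}. Write $\xi_j=c_j\eta_j$, so that $c_{j+9}=\epsilon c_j$. Then $\partial\xi=0$ if and only if $c_j$ is independent of $j$. The kernel has dimension $1$ if $\epsilon=1$ and dimension $0$ if $\epsilon=-1$.

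For $i>2$, take the product of $X_\epsilon$ with $i-2$ copies of $\C-\{0,1\}$, each with a nontrivial local system, and apply the K\"unneth formula.
\end{proof}

\subsection{Milnor Fibers}

\noindent To make all of the local monodromies equal, we use parallel connections, following Denham and Suciu \cite{DS}.

\begin{proof}[Proof of Corollary \ref{Milnor}]
Let $h_j$ be an equation of $H_j$. Set $m_1=\dots=m_8=4$ and $m_9=38$. With new variables $y_1,\dots,y_9$, define
$$
f_\epsilon=x_0x_1x_2x_3\prod_{j=1}^9h_j\,\bigl(y_j^{m_j-1}-h_j^{m_j-1}\bigr).
$$
This is a product of $74$ distinct linear forms on $\C^{13}$. Its matroid is the parallel connection of that of $\A_\epsilon$ with nine uniform matroids of rank two, so it does not depend on $\epsilon$.

Let $U_\epsilon$ be the complement of $f_\epsilon=0$ in $\PP^{12}$. The cohomology of the Milnor fiber $f_\epsilon=1$ is the sum over $\lambda\in\mu_{74}$ of the groups $H^\bullet(U_\epsilon,\cL_\lambda)$, where $\cL_\lambda$ has monodromy $\lambda$ around each hyperplane. The summand for $\lambda=1$ is the Orlik--Solomon algebra. The coordinates $y_j/h_j$ identify $U_\epsilon$ with $X_\epsilon\times\prod_j(\C-\mu_{m_j-1})$. For $\lambda\ne1$ we obtain
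$$
\dim H^{11}(U_\epsilon,\cL_\lambda)=\dim H^2(X_\epsilon,\cL'_\lambda)\cdot\prod_j(m_j-2),
$$
where $\cL'_\lambda$ has monodromy $\lambda$ around the coordinate planes and $\lambda^{m_j}$ around $H_j$.

If $\lambda\ne\pm1$, then $37$ divides the order of $\lambda$. No nonempty proper subfamily of the weights $1,1,1,1,m_1,\dots,m_9$ has sum divisible by $37$, since either it or its complement has sum between $1$ and $36$. Theorem \ref{ESV} therefore applies, and the summand does not depend on $\epsilon$. For $\lambda=-1$ we have $\cL'_\lambda=\cL_\rho$. By Theorem \ref{Planes}, the two numbers $b_{11}$ differ by $2^8\cdot36$.
\end{proof}

\section{Constancy Along Torsion Cosets}

\noindent In this section, $X$ is a smooth connected complex variety, so $\pi$ is finitely presented. We approximate $\cS_\vrho$ by finite dimensional algebras. The locus on which one of these has a given isomorphism type is constructible and Galois invariant, and this forces it to be built from torsion cosets. The profinite completion is used in a similar way to transport twisted cohomology in \cite{EK,Suc26}.

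\subsection{Torsion Cosets}

\noindent The torsion cosets are the connected components of the algebraic subgroups of $\T^N$, and these subgroups are defined by equations $\lambda=1$ with $\lambda$ a monomial. Hence every irreducible subvariety $Y$ lies in a smallest torsion coset $Z$, and $\lambda-1$ vanishes on $Y$ only if it vanishes on $Z$. The set $Z^\circ$ is the complement in $Z$ of the zero sets of the countably many nonzero functions $\lambda-1$. In particular, the group $\{\vk:\vrho^\vk=1\}$ is constant on $Z^\circ$, and so is $D_\vrho$.

Any torsion coset either contains $Z^\circ$ or is disjoint from it. Since $\C$ is uncountable, the maximal ideals of $R_Z$ are the points of $Z^\circ$, and these are Zariski dense in $Z$.

\subsection{Finite Dimensional Approximations}

\noindent For $m\ge0$, set $F_m=\Z^N\cap[-2^m,2^m]^N$. Let $I_m\subset\C\pi$ be the intersection of the kernels of the homomorphisms $\vrho^\vk\colon\C\pi\to\C$ for $\vk\in F_m$. Define
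$$
B_m(\vrho)=\C\pi/I_m^{\,2^m}.
$$
A representation of $\pi$ is a $B_m(\vrho)$-module exactly when it has a filtration of length $2^m$ whose graded pieces are direct sums of characters $\vrho^\vk$ with $\vk\in F_m$. The tensor product of two $B_{m-1}(\vrho)$-modules is thus a $B_m(\vrho)$-module, so $\gamma\mapsto\gamma\otimes\gamma$ defines a homomorphism
$$
\Delta_m\colon B_m(\vrho)\longrightarrow B_{m-1}(\vrho)\otimes B_{m-1}(\vrho).
$$

\begin{lemma}\label{Approx}
For each $m$, the dimension of $B_m(\vrho)$ is bounded independently of $\vrho$. As a Hopf algebra of functions on $\pi$, we have $\cO(\cS_\vrho)=\bigcup_mB_m(\vrho)^*$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_r$ generate $\pi$ as a monoid, and let $b_1,\dots,b_c$ lift a basis of $\C\pi/I_m$, where $c\le|F_m|$. As a left ideal, $I_m$ is generated by the $rc+1$ relations that express $1$ and the $\gamma_ib_j$ in this basis. Then $I_m^n$ is generated by their $n$-fold products, so $\dim I_m^n/I_m^{n+1}\le c(rc+1)^n$.

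The composition factors of a representation of $\cS_\vrho$ are characters $\vrho^\vk$. Conversely, if a finite dimensional representation $\tau$ of $\pi$ has only such factors, then the Zariski closure of the image of $(\tau,\vrho)$ is an extension of $D_\vrho$ by a unipotent group, so $\tau$ extends to $\cS_\vrho$. Since $\theta_\vrho$ is Zariski dense, both sides are the algebra of matrix coefficients of these representations.
\end{proof}

\begin{definition}
An \emph{$m$-isomorphism} from $\vrho$ to $\vrho'$ is an algebra isomorphism $B_m(\vrho)\to B_m(\vrho')$ that matches $\vrho^\vk$ with $\vrho'^\vk$ for all $\vk\in F_m$, and such that the induced isomorphisms $B_j(\vrho)\to B_j(\vrho')$, for $j\le m$, commute with the maps $\Delta_j$. Let $C_m(\vrho)$ be the set of $\vrho'\in\T^N$ for which one exists.
\end{definition}

\begin{lemma}\label{Limit}
The groups $\cS_\vrho$ and $\cS_{\vrho'}$ are isomorphic as extensions if and only if $\vrho'\in C_m(\vrho)$ for all $m$.
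\end{lemma}

\begin{proof}
An isomorphism of extensions preserves the subspaces $B_m^*$, by the description of $B_m$-modules in terms of filtrations. It therefore gives $m$-isomorphisms for all $m$.

Conversely, suppose that the set $P_m$ of $m$-isomorphisms is nonempty for all $m$. It is a torsor under the linear algebraic group of $m$-automorphisms of $\vrho$. For $n\ge m$, the images of the $P_n$ in $P_m$ form a decreasing sequence of cosets of closed subgroups, which must stabilize. Thus $\varprojlim P_m$ is nonempty. By Lemma \ref{Approx}, an element of it dualizes to an isomorphism of Hopf algebras that matches the functions $\vrho^\vk$ and $\vrho'^\vk$.
\end{proof}

\begin{lemma}\label{Constructible}
The set $C_m(\vrho)$ is constructible.
\end{lemma}

\begin{proof}
An algebra $B$ of dimension $d$ with a homomorphism $\pi\to B^\times$ is specified by finitely many complex numbers that satisfy polynomial equations. It is a quotient of $B_m(\vrho')$ exactly when two conditions hold. First, the words of length at most $d$ in the $\gamma_i$ span $B$. Second, $B$ has characters with values $\vrho'^\vk(\gamma_i)$, for $\vk\in F_m$, whose common kernel has zero $2^m$-th power.

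These conditions are first-order over $\C$ in $\vrho'$ and the numbers that specify $B$. Such a quotient equals $B_m(\vrho')$ when there is none of larger dimension. By the uniform bound in Lemma \ref{Approx}, this too is a first-order condition, and so is the existence of an $m$-isomorphism. Chevalley's theorem gives the result.
\end{proof}

\subsection{The Galois Action}

\noindent Choose a finitely generated field over which $X$ and $x_0$ are defined. Its absolute Galois group $\Gamma$ acts on the profinite completion $\widehat\pi$. Fix a prime $\ell$ and a field isomorphism $\C\cong\Ql$. Call $\vrho$ \emph{integral} if its entries lie in $\Zl^\times$. It then extends continuously to $\widehat\pi$, and composition with $\sigma\in\Gamma$ gives another integral point $\vrho^\sigma$.

The integral points form an $\ell$-adically open subset of $\T^N$. The distance $\sup_{\gamma\in\widehat\pi}|\vrho(\gamma)-\vrho'(\gamma)|$ is attained on generators of $\pi$. It defines the $\ell$-adic topology on this subset, and $\Gamma$ acts by isometries. The next statement is \cite[Theorem 1.2]{EK} for the smooth variety $X^N$, whose character group is $\T^N$.

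\begin{theorem}[Esnault and Kerz]\label{EK}
Let $C\subset\T^N$ be Zariski closed, and suppose that its set of integral points is stable under $\Gamma$. Then each irreducible component of $C$ that contains an integral point is a torsion coset. \qed
\end{theorem}

\begin{lemma}\label{Galois}
If $\vrho$ is integral and $\sigma\in\Gamma$, then $\cS_\vrho$ and $\cS_{\vrho^\sigma}$ are isomorphic as extensions.
\end{lemma}

\begin{proof}
A finite dimensional representation of $\pi$ with composition factors $\vrho^\vk$ is given by triangular matrices over a finite extension of $\Q_\ell$, with units on the diagonal. After conjugation by a suitable diagonal matrix, the images of the $\gamma_i$ have integral entries. The representation therefore extends continuously to $\widehat\pi$. Thus $\cO(\cS_\vrho)$ is the Hopf algebra of matrix coefficients of the continuous representations of $\widehat\pi$ with composition factors $\vrho^\vk$. The map $f\mapsto f\circ\sigma$ carries it isomorphically onto $\cO(\cS_{\vrho^\sigma})$ and sends $\vrho^\vk$ to $(\vrho^\sigma)^\vk$.
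\end{proof}

\subsection{The Constancy Theorem}

\begin{proof}[Proof of Theorem \ref{Constancy}(a)]
Call a constructible subset of $\T^N$ \emph{arithmetic} if, for every $\ell$ and every isomorphism $\C\cong\Ql$, its set of integral points is stable under $\Gamma$. By Lemmas \ref{Limit}, \ref{Constructible}, and \ref{Galois}, each $C_m(\vrho)$ is arithmetic.

The difference of two arithmetic sets is arithmetic. So is the Zariski closure of one, because the Zariski closure of a constructible set over $\Ql$ is its $\ell$-adic closure. A finitely generated subring of $\C$ embeds in $\Zl$ for some $\ell$, and the embedding extends to an isomorphism $\C\cong\Ql$. Hence any given point of $\T^N$ is integral for some choice. Theorem \ref{EK} now shows that each closed arithmetic set is a finite union of torsion cosets.

If $C$ is a nonempty arithmetic set, then $C=\overline C-(\overline C-C)$, and $\overline C-C$ is arithmetic of smaller dimension. By induction, $C$ is a Boolean combination of torsion cosets. It therefore contains $Z^\circ$ or is disjoint from it. So if $\vrho\in Z^\circ$, then $Z^\circ\subset C_m(\vrho)$ for all $m$, and Lemma \ref{Limit} applies.
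\end{proof}

\begin{proof}[Proof of Theorem \ref{Constancy}(b)]
Set $R=R_Z$, and let $\vrho_Z\colon\pi\to(R^\times)^N$ be the tautological homomorphism. Use it to define $I_m\subset R\pi$ and $B_m=R\pi/I_m^{\,2^m}$ as before. If two of the characters $\vrho_Z^\vk$ differ at $\gamma$, then their difference at $\gamma$ is a unit of $R$. By the Chinese remainder theorem, $R\pi/I_m$ is a product of copies of $R$, one for each distinct character. It follows that $B_m$ specializes to $B_m(\vrho)$ at every $\vrho\in Z^\circ$.

The argument of Lemma \ref{Approx} shows that $B_m$ is a finitely generated $R$-module. By part (a), its fibers at all maximal ideals have the same dimension. As $R$ is a domain whose maximal ideals are dense in its spectrum, $B_m$ is projective. Thus $\varinjlim\Hom_R(B_m,R)$ is flat, and its formation commutes with specialization. It is a commutative Hopf algebra, with product dual to the maps $\Delta_m$, coproduct dual to multiplication, and antipode induced by $\gamma\mapsto\gamma^{-1}$. Let $\mathcal G$ be its spectrum. Evaluation at elements of $\pi$ defines $\pi\to\mathcal G(R)$, and Lemma \ref{Approx} identifies the fibers.
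\end{proof}

\begin{remark}
Theorem \ref{Constancy}(a) fails for arbitrary manifolds. For the complement of the figure-eight knot, $\T=\C^*$, and both $2$ and $(3+\sqrt5)/2$ lie in $\T^\circ$. The Alexander polynomial is $t^2-3t+1$. Hence $\dim H_1(\fu_\rho)=\sum_k\dim H^1(X,\cL_{\rho^k})$ equals $1$ at the first point and $3$ at the second.
\end{remark}

\end{document}
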